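\documentclass[12pt,a4paper,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\renewcommand{\phi}{\varphi}
\renewcommand{\labelenumi}{(\alph{enumi})}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\gr}{gr}
\def\R{\mathbb R}
\def\T{\mathbb T}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{\textbf{On the conservation of energy for continuous limits of Hamiltonian flows}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that a $C^0$ limit of autonomous Hamiltonian flows need not conserve any energy. On every closed symplectic manifold of dimension at least four some such limit has a dense orbit, and on toric manifolds some such limit is ergodic. These flows can be H\"older in time with any exponent below $1/4$. Above the exponent $1/2$, every limit flow is generated by a unique continuous Hamiltonian, and conserves it.
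\end{abstract}

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$, and let $\phi^t$ be a continuous flow on $M$. Call $\phi$ a \emph{limit flow} if there are smooth Hamiltonians $H_k(t,x)$ whose isotopies $\phi_k^t$ converge to $\phi^t$ uniformly on $[0,1]\times M$. No convergence is required of the $H_k$ themselves. Does such a flow have a Hamiltonian? Does it conserve any energy at all?

When the $H_k$ do converge uniformly, we are in the framework of Oh and M\"uller \cite{OM}. Viterbo \cite{V06} proved that their normalized limit is then determined by the flow, and it follows that this limit is autonomous and conserved \cite{Oh}. Uniqueness was extended to weaker modes of convergence in \cite{BS,HLS}. All these results take the limiting Hamiltonian as given. Infinite twists \cite{OM} provide limit flows with an unbounded Hamiltonian, but they still preserve its level sets. We know of no earlier result that produces a Hamiltonian from the flow alone in dimension above two, and of no earlier example without first integrals.

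The answer depends on regularity in time. Fix a Riemannian distance $d$ on $M$. We say that $\phi$ is \emph{of class $C^\alpha$} if $d(\phi^t(x),x)\le A|t|^\alpha$ for some $A$, all $x$ and all $|t|\le1$. In the variable $x$ only continuity is assumed.

\begin{theorem}\label{thm:erg}
Let $n\ge2$ and $0<\alpha<1/4$.
\begin{enumerate}
\item $M$ carries a limit flow of class $C^\alpha$ with a dense orbit.
\item If $M$ is toric, it carries a limit flow of class $C^\alpha$ which is ergodic for the Liouville measure. On any $M$, each symplectically embedded closed ellipsoid is preserved by a limit flow of class $C^\alpha$ which is ergodic on it.
\end{enumerate}
In each case one can take $H_k=H\circ\Psi_k^{-1}$, with a single smooth autonomous $H$ and Hamiltonian diffeomorphisms $\Psi_k$.
\end{theorem}

For the positive result, we say that a continuous function $H$ \emph{generates} $\phi$ if, for every smooth $F$ and small $t$, the spectral distance at time $t$ between $\phi$ and the flow of $F$ is at most $t\osc(H-F)$. Here $\osc=\max-\min$. Definition \ref{def:gen} makes this precise.

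\begin{theorem}\label{thm:ex}
Let $\phi$ be a limit flow.
\begin{enumerate}
\item If $H$ generates $\phi$, then $\phi$ determines $H$ up to a constant, $H$ determines $\phi$, and $H\circ\phi^t=H$. If the $H_k$ converge uniformly to $K$, then $K(t,\cdot)$ generates $\phi$ for each $t\in[0,1)$.
\item If $\phi$ is of class $C^\alpha$ with $1/2<\alpha\le1$, then it is generated by a function which is H\"older of exponent $2-1/\alpha$.
\item On every $M$ there is a limit flow of class $C^{1/2}$ which is generated by no continuous function.
\end{enumerate}
\end{theorem}

\begin{remark}
a) Oxtoby and Ulam \cite{OU} constructed ergodic continuous flows that preserve volume, and Katok \cite{Ka} constructed smooth Hamiltonian flows that are ergodic on energy levels. The flows of Theorem \ref{thm:erg}(b) are ergodic across the energy levels, which no smooth Hamiltonian flow can be.

b) By a theorem of Schlenk \cite[Chapter 6]{Sc}, the ellipsoid may be chosen to fill any proportion less than one of the volume of $M$.

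c) The hypothesis $n\ge2$ is needed, since no flow on the two-sphere has a dense orbit.

d) Part (a) of Theorem \ref{thm:ex} only shows that our notion of generation behaves as expected. For $\phi=\Id$ it gives back the theorem of \cite{V06} for smooth $H_k$. The notion is a local version of the generalized flows of \cite{Hu}.
\end{remark}

There is thus a critical exponent for the conservation of energy, as in Onsager's problem for the Euler equations.

\begin{Cor}\label{cor:crit}
Let $n\ge2$, and let $\alpha_M$ be the infimum of the $\alpha$ such that every limit flow of class $C^\alpha$ on $M$ has a non-constant continuous first integral. Then
$$1/4\le\alpha_M\le1/2 .$$
Moreover, a limit flow with a dense orbit is not produced by any uniformly convergent sequence of Hamiltonians.
\end{Cor}

\begin{proof}[Proof of the Corollary, assuming the theorems]
Constants generate the trivial flow. By Theorem \ref{thm:ex}(a), a generator of a non-trivial flow is therefore a non-constant first integral. This gives the last assertion and, with Theorem \ref{thm:ex}(b), the upper bound. The lower bound is Theorem \ref{thm:erg}(a).
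\end{proof}

\section{On diffeomorphisms almost commuting with a translation}

Let $n\ge2$. Consider $\R\times\R\times\R^{2n-2}$ with coordinates $(q,p,z)$ and the standard symplectic form. The signs are such that the function $p$ generates $\partial_q$, so that $q$ generates $-\partial_p$. We write $\phi_f^t$ for the flow of a function $f$. A symplectic map commuting with translation in $q$ preserves $p$ up to a constant. We shall see that a map which almost commutes with it can change $p$ by a definite amount, on a definite proportion of a box.

Let $Z=(-1,1)^{2n-2}$. Fix a function $g_0$ with compact support in $Z$ whose time one map displaces a closed ball centred at $0$. Fix a radial function $k_0$ with values in $[0,1]$, supported in that ball and equal to $1$ on a smaller open ball $Z^+$ centred at $0$.

\begin{proposition}\label{prop:plug}
Let $\ell>0$, and let $\tau$ be a smooth function with compact support in $(1,T-1)$ whose derivative $\chi=\tau'$ satisfies $|\chi|\le\ell$. For every large integer $m$ and $r=\ell/m$, there is a Hamiltonian diffeomorphism $\Psi$ with compact support in $(0,T)\times(-13\ell,13\ell)\times rZ$ such that
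\begin{equation}\label{eq:core}
\Psi(q,p,z)=(q,p+\chi(q),z)\qquad\text{if } |p|\le\ell,\ z\in rZ^+,
\end{equation}
and such that, at every point and for $|t|\le1$,
\begin{equation}\label{eq:almost}
\Psi(q+t,p,z)-\Psi(q,p,z)=(t,\xi,0)+O\big(\min(r,r^{-3}|t|)\big)
\end{equation}
for some $\xi$ with $|\xi|\le2|\chi(q+t)-\chi(q)|$.
\end{proposition}

In this section the constants in $O(\cdot)$ may depend on $\tau$ and $\ell$, but not on $m$. Fix $\alpha\in(0,1/4)$. For flows on $M$ we put
$$D(\phi,\psi)=\sup_{x\in M,\ 0<|t|\le1}\frac{d(\phi^t(x),\psi^t(x))}{|t|^\alpha},\qquad (\Psi\cdot\phi)^t=\Psi\phi^t\Psi^{-1}.$$
By a \emph{box} for a Hamiltonian flow $\phi$ we mean a symplectic embedding
$$J:(-2,T+2)\times(-13\ell,13\ell)\times rZ\longrightarrow M$$
which carries translation in $q$ to $\phi$.

\begin{Cor}\label{cor:plug}
Consider finitely many disjoint boxes for $\phi$, with first derivatives bounded independently of $m$. Assume that each satisfies
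\begin{equation}\label{eq:slow}
|\chi'(q)|\,|\partial_pJ(q',p,z)|\le\varepsilon\qquad\text{whenever }|q-q'|\le3 .
\end{equation}
Insert the map of the proposition in each box, and extend it by the identity to a Hamiltonian diffeomorphism $\Psi$ of $M$. Then
$$D(\Psi\cdot\phi,\phi)\le2\varepsilon+O(r^{1-4\alpha}).$$
\end{Cor}

\begin{remark}
A shift of $p$ along a thin tube can be cut off by taking a commutator with a map that displaces the tube. This device is familiar from Hofer geometry \cite{EP}, and it is close in spirit to the quantitative $h$-principle of \cite{BO}. One commutator produces a shift and an error of the same size. The point below is to compose many of them so that the shifts add up while the errors do not.
\end{remark}

Put $g(z)=r^2g_0(z/r)$, $k(z)=k_0(z/r)$ and $\kappa=k-k\circ\phi_g^{-1}$. The two terms of $\kappa$ have disjoint supports, so $|\kappa|\le1$, and $\kappa=1$ on $rZ^+$. For $1\le j\le m$ let
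$$b_j=13\ell-10jr .$$
Choose a cutoff $\rho_j(p)$ with values in $[0,1]$, equal to $1$ for $|p|\le b_j$ and to $0$ for $|p|\ge b_j+r$, with $\rho_j'=O(r^{-1})$ and $\rho_j''=O(r^{-2})$. The time one maps of $-\tau k/m$, of $-\tau\kappa/m$ and of $\rho_jg$ are
\begin{align*}
\Sigma(q,p,z)&=\big(q,\ p+\chi(q)k(z)/m,\ \phi_k^{-\tau(q)/m}(z)\big),\\
\Lambda(q,p,z)&=\big(q,\ p+\chi(q)\kappa(z)/m,\ \phi_\kappa^{-\tau(q)/m}(z)\big),\\
\Gamma_j(q,p,z)&=\big(q+\rho_j'(p)g(z),\ p,\ \phi_g^{\rho_j(p)}(z)\big).
\end{align*}

\begin{lemma}\label{lem:step}
For $m$ large, $\Psi_j=\Sigma\Gamma_j\Sigma^{-1}\Gamma_j^{-1}$ is a Hamiltonian diffeomorphism with compact support in $(0,T)\times(-13\ell,13\ell)\times rZ$. Moreover:
\begin{enumerate}
\item $\Psi_j=\Lambda$ where $|p|\le b_j-r$, and $\Psi_j=\Id$ where $|p|\ge b_j+2r$;
\item $\Psi_j$ changes $p$ by at most $2r$, and changes $q$ and $z$ by $O(r)$;
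\item the derivative of $\Psi_j$ is $O(r^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $\Sigma^{\pm1}$ preserve $q$ and change $p$ by at most $r$. The maps $\Gamma_j^{\pm1}$ preserve $p$ and change $q$ by $O(r)$. All of them are the identity for $z$ outside a compact subset of $rZ$. This gives (b).

Starting from $|p|\ge b_j+2r$, both $\Gamma_j^{-1}$ and $\Gamma_j$ act trivially in the commutator. Starting from $|p|\le b_j-r$, they act as $\phi_g^{\mp1}$ on $z$ alone. In that case $\Gamma_j\Sigma^{-1}\Gamma_j^{-1}$ is the time one map of $\tau\,(k\circ\phi_g^{-1})/m$, and $\Psi_j=\Lambda$. This gives (a).

Away from the support of $\tau$ we have $\Sigma=\Id$, so $\Psi_j$ has the stated support. Replacing $g$ by $sg$, $s\in[0,1]$, gives a symplectic isotopy from $\Id$ to $\Psi_j$ with compact support in the same box. Such an isotopy is generated by a Hamiltonian with compact support in the box.

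By scaling, the derivative of $\Gamma_j^{\pm1}$ is $O(1)$. Next, $\phi_k^t(z)=r\phi_{k_0}^{t/r^2}(z/r)$. Since $k_0$ is radial, the derivative of $\phi_{k_0}^t$ grows at most linearly in $t$. As $\tau/(mr^2)=O(r^{-1})$, the derivative of $\phi_k^{\mp\tau/m}$ in $z$ is $O(r^{-1})$. The other entries of the derivative of $\Sigma^{\pm1}$ are $O(1)$. This gives (c).
\end{proof}

\begin{proof}[Proof of the proposition]
Set $\Psi=\Psi_m\circ\dots\circ\Psi_1$, so that the widest step is applied first. Fix a point $(q,p,z)$ and put $c=\chi(q)\kappa(z)$. Let $i$ be the least integer in $[0,m-1]$ such that
$$|p+ic/m|>b_{i+1}-2r,$$
and let $i=m$ if there is none. The first $i$ steps act on our point as $\Lambda$, which preserves $q$ and $\kappa$. The next step leaves the point in the region $|p|>b_{i+1}-4r$, where all later steps are the identity. These inequalities hold with room to spare. Hence, in a neighbourhood of the point,
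\begin{equation}\label{eq:once}
\Psi=\Psi_{i+1}\circ\Lambda^i\qquad(\text{with }\Psi_{m+1}=\Id).
\end{equation}

If $|p|\le\ell$ and $z\in rZ^+$, then $|p+i'c/m|\le2\ell\le b_m-2r$ for all $0\le i'\le m$. So $i=m$, which proves \eqref{eq:core}.

We have $\partial_q\Lambda^i=O(r^{-1})$ uniformly for $i\le m$, because $d\kappa=O(r^{-1})$. By \eqref{eq:once} and Lemma \ref{lem:step}(c), $\partial_q\Psi=O(r^{-3})$. This proves \eqref{eq:almost} for $|t|\le r^4$, with $\xi=0$.

For larger $t$ we describe $\Psi$ up to an error $O(r)$. The function $s\mapsto|p+sc|+10\ell s$ increases with slope at least $9\ell$, and for $s\in[0,1]$ it is $1$-Lipschitz in $c$. Let $s_p(c)$ be the largest $s\in[0,1]$ at which it is at most $13\ell-12r$, with $s_p(c)=0$ if there is none. The definition of $i$ gives $|i/m-s_p(c)|\le1/m$. Also $|s_p(c)-s_p(c')|\le|c-c'|/(9\ell)$, so that $c\mapsto s_p(c)c$ is $2$-Lipschitz on $[-\ell,\ell]$. By \eqref{eq:once} and Lemma \ref{lem:step}(b),
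$$\Psi(q,p,z)=\big(q,\ p+s_p(c)c,\ z\big)+O(r),\qquad c=\chi(q)\kappa(z).$$
Subtracting these formulas at $q+t$ and at $q$ proves \eqref{eq:almost} for $|t|\ge r^4$.
\end{proof}

\begin{proof}[Proof of the Corollary]
We must compare $\Psi\phi^t(x)$ with $\phi^t\Psi(x)$ for $|t|\le1$. They coincide unless $x$ or $\phi^t(x)$ lies in the support of $\Psi$. In that case all the points concerned lie in a single box, which is convex in its coordinates. By \eqref{eq:almost} and \eqref{eq:slow}, the segment joining the two points has length at most $2\varepsilon|t|+O(\min(r,r^{-3}|t|))$ in $M$. Finally, $\min(r,r^{-3}|t|)\le r^{1-4\alpha}|t|^\alpha$.
\end{proof}

\section{Proof of Theorem \ref{thm:erg}}

We use the conjugation method of Anosov and Katok \cite{AK}, in the Baire category form of Fathi and Herman \cite{FH}. In that method the conjugacies commute exactly with a periodic flow, and so preserve its energy. Ours come from Corollary \ref{cor:plug}.

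Let $\phi$ be the flow of a smooth function $H$, and let $G$ be a group of Hamiltonian diffeomorphisms. Denote by $X_G$ the closure, for the distance $D$, of $\{\Psi\cdot\phi\mid\Psi\in G\}$. It is a complete metric space, and its elements are limit flows of class $C^\alpha$ of the form required in the theorem. Convergence in $X_G$ implies uniform convergence on bounded time intervals. Each $\Psi\in G$ acts on $X_G$ by a homeomorphism.

Both parts of the theorem use the same model. Let $P\subset\R^n$ be bounded, convex and open. Suppose that $\T^n\times P$, with angle and action coordinates $(\vartheta,I)$, is symplectically embedded in $M$. Fix $v\in\R^n$ with rationally independent coordinates and put $Q(I)=\langle v,I\rangle$. Suppose that $H=h(Q)$ on $\T^n\times P$, with $h'>0$ on $Q(P)$. Then
$$\phi^t(\vartheta,I)=(\vartheta+th'(Q)v,\ I),$$
and $\phi$ is minimal and ergodic on each torus $\T_I=\T^n\times\{I\}$.

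Choose a point $(\vartheta_0,I_0)$ and a vector $w$ with $Q(w)=1$. The scalar product pairs $w^\perp$ perfectly with $v^\perp$, so dual bases identify $z\in\R^{2n-2}$ with $(\vartheta',I')\in w^\perp\times v^\perp$. Define $\lambda=\lambda(p)$ by $h(\lambda)=h(Q(I_0))+p$, and set
\begin{equation}\label{eq:box}
J(q,p,z)=\big(\vartheta_0+qh'(\lambda)v+\vartheta',\ \ I_0+(\lambda-Q(I_0))w+I'\big).
\end{equation}
This map is symplectic and carries translation in $q$ to $\phi$. Assume that the segment of actions given by $|p|\le13\ell$, $I'=0$ lies in $P$. Since $\phi$ has no periodic orbit in $\T^n\times P$, the map $J$ is then a box for any given $T$, once $r$ is small. We have $|\partial_pJ|\le C(1+|q|)$, and $|\partial_pJ|\le C$ if $h$ is affine, with $C$ independent of $T$, $r$ and $\vartheta_0$.

\subsection*{Ergodic flows}

Let $B$ be the toric manifold $M$, or the given ellipsoid. It contains an open subset $\T^n\times P$ of full measure. The function $Q$ is smooth near $B$. We take $H=Q$ near $B$, cut off arbitrarily elsewhere. Let $G$ be the group generated by Hamiltonians with compact support in $\T^n\times P$.

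Every $\psi\in X_G$ preserves $B$ and its normalized Liouville measure $\mu$. Let $\|\cdot\|$ be the norm of $L^2(\mu)$, let $E_\psi$ be the orthogonal projection on the $\psi$-invariant functions, and put $A^\psi_sf=\frac1s\int_0^sf\circ\psi^t\,dt$. The operator $E_\phi$ is averaging over the tori, and
$$\|E_{\Psi\cdot\phi}f\|=\|E_\phi(f\circ\Psi)\|.$$

Call a pair $(e,\Pi)$ \emph{admissible} if $Q(e)>0$ and
$$\Pi=\{I_0+se+y\mid |s|\le1,\ y\in Y\},$$
where $Y$ is a closed ball about $0$ in $v^\perp$, and if the larger set obtained by allowing $|s|\le13$ lies in $P$.

\begin{lemma}\label{lem:gap}
For each $a>0$ there is $c_1>0$ with the following property. If $u:P\to[-1,1]$ has mean zero and $\|u\|\ge a$, then some admissible pair satisfies
$$\int_\Pi|u(I+e)-u(I)|^2dI\ge c_1 .$$
\end{lemma}

\begin{proof}
Otherwise there is a sequence $u_j$ of such functions for which all these integrals tend to $0$. Let $W$ be a ball such that the concentric ball $100$ times larger lies in $P$. If $Q(e)>0$ and $|e|\le\operatorname{diam}W$, then $W$ is covered by finitely many sets $\Pi$ admissible for $e$. Hence $\int_W|u_j(I+e)-u_j(I)|^2dI\to0$. By dominated convergence in $e$ and by symmetry,
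$$\iint_{W\times W}|u_j(I)-u_j(I')|^2\,dI\,dI'\to0 .$$
Since $P$ is connected and the $u_j$ are bounded, the same holds over $P\times P$. But that integral equals $2|P|^2\|u_j\|^2\ge2|P|^2a^2$.
\end{proof}

\begin{lemma}\label{lem:gain}
For each $a>0$ there is $c_2>0$ with the following property. Let $f:B\to[-1,1]$ be continuous, with mean zero and $\|E_\phi f\|\ge a$. Then there are $\Psi\in G$, with $\Psi\cdot\phi$ arbitrarily close to $\phi$, such that
$$\|E_{\Psi\cdot\phi}f\|^2\le\|E_\phi f\|^2-c_2 .$$
\end{lemma}

\begin{proof}
The function $u=E_\phi f$ is a continuous function of $I\in P$. Take $(e,\Pi)$ from Lemma \ref{lem:gap}, and put $\ell=Q(e)$ and $w=e/\ell$. Fix $\tau_0$ with compact support in $(0,1)$ such that $|\tau_0'|\le1$, $\tau_0'=0$ on $[0,\frac18]$ and $\tau_0'=1$ on $[\frac14,\frac38]$. Let $\tau(q)=\ell T\tau_0(q/T)$. Then \eqref{eq:slow} holds for any given $\varepsilon$ once $T$ is large.

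We now place many disjoint boxes \eqref{eq:box}. The angles in such a box run over a translate of a fixed parallelepiped $K$, which embeds in $\T^n$ for small $r$. Take a maximal family of disjoint translates of $K$. The corresponding translates of $K-K$ cover $\T^n$, so the family fills at least a proportion $2^{-n}$ of $\T^n$. In the variable $I'$, pack $Y$ with a grid of cubes of side $2r$. Each choice of a translate of $K$ and of a cube gives a box, and these boxes are disjoint. Let $\Psi\in G$ be given by Corollary \ref{cor:plug}. Taking $T$ large and then $r$ small, we make $\Psi\cdot\phi$ as close to $\phi$ as we wish.

Let $F=u\circ\Psi$. Let $\mathcal S$ be the union, over all boxes, of the sets
$$\{0\le q\le T/8,\ \ |p|\le\ell,\ \ z\in rZ^+\}.$$
By \eqref{eq:core}, on $\mathcal S$ we have $F\circ\phi^{T/4}-F=u(I+e)-u(I)$. Since $u$ is continuous, for $T$ large and $r$ small this gives
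$$\|F\circ\phi^{T/4}-F\|^2\ \ge\ \frac{2^{-n}}{10}\,\frac{|Z^+|}{|Z|}\,\frac{c_1}{|P|}\ =:\ 8c_2 .$$
The left side is at most $4\|F-E_\phi F\|^2$, and $\|F\|=\|u\|$. Therefore
$$\|E_{\Psi\cdot\phi}u\|^2=\|E_\phi F\|^2\le\|u\|^2-2c_2 .$$

It remains to replace $u$ by $f$. Given $\eta>0$, the mean ergodic theorem provides $s$ with $\|A_s^\phi f-u\|<\eta$. For $\psi$ close to $\phi$ we still have $\|A^\psi_sf-u\|<\eta$. As $E_\psi f=E_\psi A_s^\psi f$, we get $\|E_\psi f-E_\psi u\|<\eta$. Take $\eta$ small compared with $c_2$, and $\psi=\Psi\cdot\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}(b)]
Let $f:B\to[-1,1]$ be continuous with mean zero. The function
$$N_f(\psi)=\|E_\psi f\|=\inf_{s>0}\|A_s^\psi f\|$$
is upper semicontinuous on $X_G$. Let $\mathcal N\subset X_G$ be open and non-empty, and let $a$ be the infimum of $N_f$ over the flows $\Psi\cdot\phi\in\mathcal N$, $\Psi\in G$.

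Suppose $a>0$. Choose $\Psi\cdot\phi\in\mathcal N$ with $N_f(\Psi\cdot\phi)^2<a^2+c_2$. Lemma \ref{lem:gain}, applied to $f\circ\Psi$, gives $\Psi'$ such that $(\Psi\Psi')\cdot\phi$ still lies in $\mathcal N$ and has $N_f<a$. This is a contradiction.

Hence each set $\{N_f<1/j\}$ is open and dense. By Baire's theorem, some $\psi\in X_G$ has $N_f(\psi)=0$ for a countable dense family of such $f$. This flow is ergodic.
\end{proof}

\subsection*{Flows with a dense orbit}

Now take $v$ with positive coordinates, so large that the ellipsoid $B=\{Q<1\}$ has its closure in a Darboux chart. Let $P=\{I\mid I_1,\dots,I_n>0,\ Q(I)<1\}$, and let $G$ be the whole group of Hamiltonian diffeomorphisms of $M$.

For $j\ge2$ let $B_j=\{Q\le1-1/j\}$. The complement of $B_j$ is connected, so its compactly supported Hamiltonian diffeomorphisms act transitively on finite sets of a given size. We may thus choose $\Theta_j\in G$, equal to the identity on $B_j$, such that $\Theta_j(B)$ is $1/j$-dense in $M$.

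Let $H=h(Q)$ on $B$ and $H=0$ elsewhere, where $h$ is smooth, $h'>0$ on $[0,1)$ and $h=0$ on $[1,\infty)$. We choose $h'$ to decay so fast at $1$ that
$$\big(1+\max_M\|D\Theta_j^{-1}\|\big)\,\sup_{M\setminus B_j}|dH|\longrightarrow0 .$$
Then $d(H\circ\Theta_j^{-1})\to dH$ uniformly, and Gronwall's lemma gives
\begin{equation}\label{eq:theta}
D(\Theta_j\cdot\phi,\phi)\longrightarrow0 .
\end{equation}

For non-empty open sets $U,V\subset M$, let $\mathcal O(U,V)$ be the open set of those $\psi\in X_G$ for which $\psi^t(U)$ meets $V$ for some $t$. Note that $\Psi\cdot\mathcal O(\Psi^{-1}U,\Psi^{-1}V)=\mathcal O(U,V)$.

\begin{lemma}\label{lem:reach}
If $U$ and $V$ meet $B$, then $\phi$ lies in the closure of $\mathcal O(U,V)$.
\end{lemma}

\begin{proof}
Fix $I_*\in P$. Call $I\in P$ \emph{good} if the conclusion holds whenever $U$ meets $\T_{I_*}$ and $V$ meets $\T_I$. It suffices to show that every $I$ is good. The point $I_*$ is good, since $\phi$ is minimal on $\T_{I_*}$. We claim that if $I_0$ is good, then so is $I_0+e$ for all $e$ with $Q(e)\ne0$ which are small enough, locally uniformly in $I_0$. Any two points of $P$ are joined by finitely many such steps, so the claim proves the lemma.

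Put $w=e/Q(e)$, $p_1=h(Q(I_0+e))-h(Q(I_0))$ and $\ell=|p_1|$. The segment of actions used in \eqref{eq:box} has length $O(|e|)$, so it lies in $P$ for $e$ small.

Let $\varepsilon>0$. Since $\int^\infty dq/q$ diverges, there is a function $\chi$ with compact support in $(1,\infty)$ such that $|\chi|\le\ell$, $|\chi'(q)|\le\varepsilon/q$, and $\chi(q_1)=p_1$ for some $q_1$. Adding a long shallow bump far to the right, we also arrange $\int\chi=0$. Thus $\chi=\tau'$ with $\tau$ supported in some interval $(1,T-1)$. Condition \eqref{eq:slow} holds with a fixed multiple of $\varepsilon$ in place of $\varepsilon$.

Suppose that $U$ meets $\T_{I_*}$ and $V$ meets $\T_{I_0+e}$. Choose $\vartheta_0$ so that $J(q_1,p_1,0)\in V$, and let $\Psi$ be given by Corollary \ref{cor:plug} for this one box. By \eqref{eq:core}, $\Psi^{-1}V$ contains the point $J(q_1,0,0)$ of $\T_{I_0}$. For $r$ small the box covers an arbitrarily small part of $\T_{I_*}$, so $\Psi^{-1}U$ still meets $\T_{I_*}$.

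As $I_0$ is good, $\phi$ lies in the closure of $\mathcal O(\Psi^{-1}U,\Psi^{-1}V)$. Hence $\Psi\cdot\phi$ lies in the closure of $\mathcal O(U,V)$. Taking $\varepsilon$ and then $r$ small, we make $\Psi\cdot\phi$ arbitrarily close to $\phi$. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:erg}(a)]
Let $U,V$ be any non-empty open sets. For $j$ large, $\Theta_j^{-1}U$ and $\Theta_j^{-1}V$ meet $B$. By the lemma, $\Theta_j\cdot\phi$ lies in the closure of $\mathcal O(U,V)$, and by \eqref{eq:theta} so does $\phi$. Applying this to $\Psi^{-1}U$ and $\Psi^{-1}V$, we see that the closure contains every $\Psi\cdot\phi$. So $\mathcal O(U,V)$ is dense in $X_G$.

By Baire's theorem, some $\psi$ belongs to $\mathcal O(U,V)$ for all $U,V$ in a countable base. For this $\psi$, the points whose orbit meets a given $V$ form a dense open subset of $M$. A second use of Baire's theorem gives a dense orbit.
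\end{proof}

\section{On $C^0$-small isotopies}

From here on $n\ge1$. Isotopies $\theta=(\theta^s)_{s\in[0,1]}$ start at the identity, and are multiplied and inverted pointwise in $s$. Put
$$|\theta|=\max_{s,x}d(\theta^s(x),x).$$
The uniform distance from $\theta$ to $\theta'$ is then $|\theta\theta'^{-1}|$. A \emph{limit isotopy} is a uniform limit of Hamiltonian isotopies. We write $\theta_f$ for the isotopy generated by a smooth function $f$.

We recall some facts on generating functions, with homology taken over $\mathbb Z/2$. Let $N$ be a closed connected manifold. We consider Lagrangians of $T^*N$ that are Hamiltonian isotopic to the zero section, and we choose signs so that a function $f$ on $N$ generates translation by $df$. A function $S(x,\xi)$ on $N\times\R^k$ is \emph{quadratic at infinity} if it differs from a non-degenerate quadratic form in $\xi$ by a function which is bounded together with its first derivatives.

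\begin{itemize}
\item[(F1)] Each such Lagrangian has a generating function $S$ quadratic at infinity. It is unique up to constants, stabilization and fibre preserving diffeomorphisms. If $K_s$ generates an isotopy $L_s$, there is a smooth family $S_s$ of generating functions, with $\partial_sS_s$ bounded, such that $\partial_sS_s=K_s$ at the fibre critical points, viewed as points of $L_s$. See \cite{Si,V92,Th}.
\item[(F2)] Let $c_-(S)\le c_+(S)$ be the spectral values of the point class and of the fundamental class of $N$. The formula
$$\gamma(L,L')=(c_+-c_-)\big(S(x,\xi)-S'(x,\xi')\big)$$
defines a distance, which is invariant under compactly supported Hamiltonian isotopies. It satisfies $\gamma(\gr df,\gr df')=\osc(f-f')$ and $\gamma(L_0,L_1)\le\int_0^1\osc(K_s|_{L_s})\,ds$. See \cite{V92,Hu}.
\end{itemize}

For $f$ quadratic at infinity on $\R^k$, let $V^\lambda$ be the homology of $\{f<\lambda\}$ relative to a very low sublevel set. The space $V^\infty$ is one-dimensional. Let $u(f)$ be the infimum of the $\lambda$ for which $V^\lambda\to V^\infty$ is onto. Let $\beta(f)$ be the boundary depth \cite{Us}, that is, the infimum of the $b\ge0$ such that for all $\lambda$ the kernel of $V^\lambda\to V^\infty$ dies in $V^{\lambda+b}$. If $a\le f'-f\le b$, then $a\le u(f')-u(f)\le b$ and $|\beta(f')-\beta(f)|\le b-a$. Writing $S_x=S(x,\cdot)$, the function $x\mapsto u(S_x)$ is the graph selector of Chaperon and Sikorav.

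\begin{itemize}
\item[(F3)] We have $c_-(S)\le u(S_x)\le c_+(S)$. By duality, replacing $S$ by $-S$ changes $c_\pm$ and $u$ into $-c_\mp$ and $-u$, and preserves $\beta$. See \cite{V92,Us}.
\end{itemize}

Identify a neighbourhood of the diagonal in $(M\times M,-\omega\oplus\omega)$ with a neighbourhood of the zero section of $T^*M$, and let $\pi$ be the projection to the base. The letter $C$ now denotes constants depending only on these data and on the metric. If $(x,y)$ corresponds to the covector $p$, then $|p|$, $d(\pi(x,y),x)$ and $d(\pi(x,y),y)$ are all at most $Cd(x,y)$.

We call $\theta$ \emph{small} if $|\theta|<\delta_0$. Here $\delta_0$ is a constant, chosen so that all the isotopies built below from small ones have their graphs inside this neighbourhood. If $\theta$ is generated by $G_s$, its graphs form a Hamiltonian isotopy of the zero section, generated by a cutoff of $G_s(y)$. We may therefore put
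$$\gamma(\theta,\theta')=\gamma(\gr\theta^1,\gr\theta'^1).$$

This pseudo-distance is invariant under left and right multiplication by small Hamiltonian isotopies, because these act on graphs by Hamiltonian isotopies that can be cut off. For the same reason, if $g$ is a Hamiltonian isotopy of any size, then
\begin{equation}\label{eq:conj}
\gamma\big(g^1\theta (g^1)^{-1},\,g^1\theta'(g^1)^{-1}\big)=\gamma(\theta,\theta'),
\end{equation}
provided that the conjugates of $\theta$ and $\theta'$ by every $g^\lambda$, $\lambda\in[0,1]$, are small. Applying (F2) to $\theta'^{-1}\theta$ gives
\begin{equation}\label{eq:hofer}
\gamma(\theta,\theta')\le\int_0^1\osc(G_s-G'_s)\,ds .
\end{equation}

For a function $f$ with small differential, the Lagrangians $\gr\theta_f^s-s\,df$ form an isotopy whose Hamiltonian takes the values $f(y)-f(\pi(x,y))$ on them. These values are at most $C\max|df|^2$ in size. Hence
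\begin{equation}\label{eq:graph}
\gamma(\gr\theta_f^1,\gr df)\le C\max|df|^2,
\end{equation}
and consequently
\begin{equation}\label{eq:osc}
\big|\gamma(\theta_f,\theta_{f'})-\osc(f-f')\big|\le C\big(\max|df|^2+\max|df'|^2\big).
\end{equation}

The main estimate says that every small isotopy has a logarithm, up to a quadratic error.

\begin{proposition}\label{prop:log}
Let $\theta$ be a Hamiltonian isotopy with $|\theta|\le\delta\le2\delta_0$. There is a smooth function $f$ on $M$ such that
$$|df|\le C\delta\qquad\text{and}\qquad\gamma(\theta,\theta_f)\le C\delta^2 .$$
\end{proposition}

\begin{Cor}\label{cor:log}
We have $\gamma(\theta,\theta')\le C|\theta\theta'^{-1}|$, so $\gamma$ extends continuously to small limit isotopies. The extension is bi-invariant, and it satisfies \eqref{eq:conj} and the proposition. If $\gamma(\theta,\theta')=0$, then $\theta^1=\theta'^1$.
\end{Cor}

\begin{remark}
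Linear bounds for spectral invariants in terms of the $C^0$ distance go back to \cite{V92,Se,BHS}. The passage to $\theta\times\theta^{-1}$ in Lemma \ref{lem:depth} is borrowed from \cite{BHS}, and is used here at the scale $\delta$. Lemma \ref{lem:global} is a form of the inverse reduction inequality of \cite{V22}.
\end{remark}

We need three lemmas. The first is standard.

\begin{lemma}\label{lem:def}
Let $f_s$, $s\in[0,1]$, be a smooth family of functions on $\R^k$, uniformly quadratic at infinity, with $\partial_sf_s$ bounded. Suppose that $a(s)\le\partial_sf_s\le b(s)$ at the critical points of $f_s$, where $a\le b$ are continuous. Then
$$\int_0^1a\le u(f_1)-u(f_0)\le\int_0^1b,\qquad|\beta(f_1)-\beta(f_0)|\le\int_0^1(b-a).$$
\end{lemma}

\begin{proof}
Let $\varepsilon>0$. Take the zero vector field near the critical set, and the field $(a-\partial_sf_s)\nabla f_s/|\nabla f_s|^2$ away from it. A partition of unity gives a bounded field $Y_s$ with
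$$a-\varepsilon\le\partial_sf_s+df_s(Y_s)\le b+\varepsilon .$$
If $\zeta$ is its time one map, then $f_1\circ\zeta-f_0$ lies between $\int a-\varepsilon$ and $\int b+\varepsilon$. Composition with $\zeta$ changes neither $u$ nor $\beta$.
\end{proof}

Let $|\theta|\le\delta$, and let $S$ generate $\gr\theta^1$. The lemma, applied to $S_x$ as $x$ moves along a geodesic, shows that $x\mapsto u(S_x)$ is $C\delta$-Lipschitz. Applied to the family of (F1) and combined with (F3), it gives for all $x,x'\in M$
\begin{equation}\label{eq:lower}
\gamma(\theta,\Id)\ge\int_0^1\Big(\inf_{B(x,C\delta)}G_s-\sup_{B(x',C\delta)}G_s\Big)ds .
\end{equation}

\begin{lemma}\label{lem:depth}
For every $x\in M$ we have $\beta(S_x)\le C\delta^2$.
\end{lemma}

\begin{proof}
Write $\theta$ for $\theta^1$, and let $S'$ generate the graph of $\theta^{-1}$. Then $S\oplus S'$ generates the graph of $\theta\times\theta^{-1}$ in $T^*(M\times M)$, and
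$$\beta(S_x)\le\beta(S_x\oplus S'_x).$$
Indeed, after a small perturbation both functions are Morse. The filtered Morse complex of $S'_x$ splits off a summand of rank one with zero differential \cite{Ba}. The tensor product therefore contains a shifted copy of the complex of $S_x$ as a direct summand.

Use a Darboux chart centred at $x$ on both factors of $M\times M$. In these coordinates the exchange of the factors is the time one map of a unitary flow, generated by a quadratic form. Cut this form off radially between the radii $2R$ and $3R$, where $R$ is a large multiple of $\delta$ to be fixed shortly. We get a function $K$ with $|dK|\le CR$. Its flow $\sigma^\lambda$, $\lambda\in[0,1]$, is $C$-Lipschitz by scaling, and $\sigma^1$ exchanges the factors on the ball of radius $2R$. Put
$$A_\lambda=\sigma^\lambda(\theta\times\Id)\sigma^{-\lambda},\qquad\Theta_\lambda=A_\lambda\circ(\Id\times\theta^{-1}).$$
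These maps move points by at most $C\delta$, with $C$ independent of $R$. We have $\Theta_0=\theta\times\theta^{-1}$. The isotopy $\Theta_\lambda$ is generated by $K-K\circ A_\lambda^{-1}$, which is bounded by $CR\delta$.

If $R/\delta$ is a large enough constant, then $\Theta_1$ is the identity on the ball of radius $R$ about $(x,x)$. Every point of $\gr\Theta_1$ in the fibre over $(x,x)$ comes from this ball. So the fibre meets $\gr\Theta_1$ in a single point. The restriction to this fibre of a generating function of $\gr\Theta_1$ thus has one critical point, and its boundary depth is zero. By (F1) and Lemma \ref{lem:def}, $\beta(S_x\oplus S'_x)\le CR\delta\le C\delta^2$.
\end{proof}

\begin{lemma}\label{lem:global}
Let $S$ be quadratic at infinity on $M\times\R^k$, with $\beta(S_x)<b$ for all $x$. Then
$$c_+(S)-c_-(S)\le\osc_x u(S_x)+2(2n+1)b .$$
\end{lemma}

\begin{proof}
By (F3) it is enough to prove $c_+(S)\le\max_xu(S_x)+(2n+1)b$. Choose $b_0$ and $\varepsilon>0$ with $\max_x\beta(S_x)<b_0$ and $b_0+2\varepsilon\le b$. Cover $M$ by open sets $O_0,\dots,O_{2n}$, each a disjoint union of open sets $W$ so small that $|S_x-S_{x_W}|<\varepsilon$ for $x\in W$, where $x_W$ is a fixed point of $W$. For $U\subset M$ open, put
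$$\mathcal H^\lambda(U)=H_*\big(U\times\R^k,\ \{S<\lambda\}\cap(U\times\R^k)\big).$$
We consider only $\lambda>\max_xu(S_x)$.

For such $\lambda$, the exact sequence of a triple identifies $H_*(\R^k,\{S_x<\lambda\})$ with the kernel of $V^\lambda\to V^\infty$, up to a shift of degree. So this group dies when $\lambda$ is raised by $b_0$. If $U\subset W$, the map $\mathcal H^\lambda(U)\to\mathcal H^{\lambda+b}(U)$ factors through
$$H_*(U)\otimes H_*(\R^k,\{S_{x_W}<\lambda+\varepsilon\})\to H_*(U)\otimes H_*(\R^k,\{S_{x_W}<\lambda+\varepsilon+b_0\}),$$
and hence vanishes. The same then holds for any open $U\subset O_j$.

We claim that $\mathcal H^\lambda(U)\to\mathcal H^{\lambda+(j+1)b}(U)$ vanishes for $U=O_0\cup\dots\cup O_j$. Write $U=U'\cup O_j$, where $U'$ is the union of the earlier sets. After $\lambda$ is raised by $b$, the Mayer--Vietoris boundary of any class vanishes in $U'\cap O_j$. The class then comes from $U'$ and $O_j$, and by induction it dies after a further $jb$. This proves the claim.

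For $U=M$, the claim shows that every class of $M\times\R^k$, relative to a very low sublevel set, comes from the level $\lambda+(2n+1)b$. Now let $\lambda$ decrease to $\max_xu(S_x)$.
\end{proof}

\begin{proof}[Proof of the proposition]
We may assume $\delta>0$. Since the graph selector is $C\delta$-Lipschitz, there is a smooth $f$ with $|df|\le C\delta$ and $|f(x)-u(S_x)|\le\delta^2$. The function $S-f$ has the same boundary depths as $S$ on the fibres, and its selector has oscillation at most $2\delta^2$. Lemmas \ref{lem:depth} and \ref{lem:global} give $\gamma(\gr\theta^1,\gr df)\le C\delta^2$. We conclude by \eqref{eq:graph}.
\end{proof}

\begin{proof}[Proof of the Corollary]
Apply the proposition to $\theta\theta'^{-1}$ and use \eqref{eq:hofer}. This gives the Lipschitz bound, and the invariance properties pass to the limit. To extend the proposition, approximate a limit isotopy within $\delta^2$ by a Hamiltonian one.

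The last assertion follows from the commutator argument of \cite{EP}. By invariance we may suppose that $\theta'=\Id$. Assume that $\gamma(\theta,\Id)=0$ but $\theta^1\ne\Id$, and let $\theta_j\to\theta$ be Hamiltonian isotopies. Some small ball is displaced by $\theta_j^1$ for all large $j$. Take small Hamiltonian isotopies $\psi,\psi'$ supported in this ball, whose endpoints do not commute. Then $[[\psi,\theta_j],\psi']$ and $[\psi,\psi']$ have the same endpoint. By (F2) and bi-invariance,
$$0<\gamma([\psi,\psi'],\Id)\le4\gamma(\theta_j,\Id)\longrightarrow0,$$
which is absurd.
\end{proof}

\section{Proof of Theorem \ref{thm:ex}}

For a limit flow $\phi$ and $t\in[0,1]$, let $\phi[t]$ be the limit isotopy $s\mapsto\phi^{st}$. It is small for $t$ small.

\begin{definition}\label{def:gen}
A continuous function $H$ on $M$ \emph{generates} $\phi$ if
$$\gamma(\phi[t],\phi_F[t])\le t\osc(H-F)$$
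for every smooth function $F$ and every $t\in(0,1]$ such that both isotopies are small.
\end{definition}

By the next lemma, it is enough to check this condition as $t\to0$.

\begin{lemma}\label{lem:sub}
Let $\phi,\psi$ be limit flows such that $\phi[t]$ and $\psi[t]$ are small. Then
$$\gamma(\phi[t],\psi[t])\le t\,\liminf_{s\to0}\frac{\gamma(\phi[s],\psi[s])}{s}.$$
\end{lemma}

\begin{proof}
Let $j=\lfloor t/s\rfloor$. We have $\phi[js]=\phi[s]^j$, and likewise for $\psi$. Replace the factors $\phi[s]$ by $\psi[s]$ one at a time. Every intermediate product has size at most $2\delta_0$, so bi-invariance gives $\gamma(\phi[js],\psi[js])\le j\gamma(\phi[s],\psi[s])$. Let $s\to0$ and use the continuity of $\gamma$.
\end{proof}

\begin{proof}[Proof of (a)]
Suppose that $H$ and $H'$ both generate $\phi$. For smooth $F,F'$ and small $t$, the estimate \eqref{eq:osc} gives
$$t\osc(F-F')-O(t^2)\le\gamma(\phi_F[t],\phi_{F'}[t])\le t\osc(H-F)+t\osc(H'-F').$$
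Divide by $t$ and let $t\to0$, then let $F\to H$ and $F'\to H'$. We find that $H-H'$ is constant.

Suppose that $H$ generates both $\phi$ and $\psi$. The lower limit in Lemma \ref{lem:sub} is at most $2\osc(H-F)$ for every smooth $F$, so it vanishes. By Corollary \ref{cor:log}, $\phi^t=\psi^t$ for small $t$, hence for all $t$.

For conservation, fix $s\in[0,1]$. Put $g=\phi^s$ and $g_k^\lambda=\phi_k^{\lambda s}$, and write $g_k=g_k^1$. The maps $g_k^\lambda$ and their inverses form an equicontinuous family. Let $F$ be smooth. The flow of $F\circ g_k$ is $g_k^{-1}\phi_F^tg_k$. So there is $t_0>0$, independent of $k$, such that for $t\le t_0$ the conjugates of $\phi[t]$ and of $\phi_{F\circ g_k}[t]$ by all the $g_k^\lambda$ are small. By \eqref{eq:conj},
$$\gamma\big(g_k\phi[t]g_k^{-1},\phi_F[t]\big)=\gamma\big(\phi[t],\phi_{F\circ g_k}[t]\big)\le t\osc(H-F\circ g_k).$$
Let $k\to\infty$. Since $g$ commutes with $\phi$, we obtain $\gamma(\phi[t],\phi_F[t])\le t\osc(H\circ g^{-1}-F)$. Thus $H\circ g^{-1}$ also generates $\phi$, and differs from $H$ by a constant. Comparing maxima shows that this constant is zero.

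Finally, suppose that $H_k\to K$ uniformly, and let $t_1\in[0,1)$. For small $t$, the isotopies $s\mapsto\phi_k^{t_1+st}(\phi_k^{t_1})^{-1}$ converge to $\phi[t]$. They are generated by $tH_k(t_1+st,\cdot)$. By \eqref{eq:hofer},
$$\gamma(\phi[t],\phi_F[t])\le t\max_{s\in[0,1]}\osc\big(K(t_1+st,\cdot)-F\big).$$
Lemma \ref{lem:sub} now shows that $K(t_1,\cdot)$ generates $\phi$.
\end{proof}

\begin{proof}[Proof of (b)]
We use a dyadic argument of the kind found in Young integration and in the sewing lemma \cite{Gu}. Put $\delta_j=A2^{-j\alpha}$, so that $|\phi[2^{-j}]|\le\delta_j$. For $j$ large, Corollary \ref{cor:log} gives a smooth function $f_j$, which we take of mean zero, such that
$$|df_j|\le C\delta_j,\qquad\gamma(\phi[2^{-j}],\theta_{f_j})\le C\delta_j^2 .$$
Since $\phi[2^{-j}]=\phi[2^{-j-1}]^2$ and $\theta_{2f}=(\theta_f)^2$, bi-invariance gives $\gamma(\theta_{f_j},\theta_{2f_{j+1}})\le C\delta_j^2$. By \eqref{eq:osc},
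$$\osc(f_j-2f_{j+1})\le C\delta_j^2 .$$
As $\alpha>1/2$, the series $\sum2^j\delta_j^2$ converges. So $2^jf_j$ converges uniformly to a function $H$, and $\osc(H-2^jf_j)=O(2^{j(1-2\alpha)})$.

For smooth $F$, the inequality \eqref{eq:hofer} gives
$$2^j\gamma\big(\phi[2^{-j}],\phi_F[2^{-j}]\big)\le C2^j\delta_j^2+\osc(2^jf_j-F).$$
The right side tends to $\osc(H-F)$. By Lemma \ref{lem:sub}, $H$ generates $\phi$.

Lastly, for $x,y$ close to each other and $j$ large,
$$|H(x)-H(y)|=O\big(2^{j(1-\alpha)}d(x,y)+2^{j(1-2\alpha)}\big).$$
Choosing $2^{-j\alpha}$ comparable to $d(x,y)$ gives the exponent $2-1/\alpha$.
\end{proof}

\begin{proof}[Proof of (c)]
In a Darboux ball, let $K(z)$ be a non-increasing function of $|z|$ which is smooth away from $0$, equals $-\log|z|$ near $0$, and vanishes near the boundary. Its flow $\phi$, extended by the identity, rotates the sphere $|z|=\rho$ with angular speed $O(\rho^{-2})$. In time $t$ it therefore moves the points of this sphere by $O(\min(\rho,t/\rho))=O(\sqrt t)$. So $\phi$ is of class $C^{1/2}$.

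Let $K_k$ be smooth, radial and non-increasing, and equal to $K$ for $|z|\ge1/k$. The flows of the $K_k$ converge to $\phi$, so $\phi$ is a limit flow. Apply \eqref{eq:lower} to $\phi_{K_k}[t]$, with $\delta$ a multiple of $\sqrt t$, with $x=0$, and with $x'$ away from the support of $K$. Letting $k\to\infty$, we get
$$\gamma(\phi[t],\Id)\ge t\big(\tfrac12\log(1/t)-O(1)\big).$$
A continuous generator $H$ would give $\gamma(\phi[t],\Id)\le t\osc H$, which is impossible for small $t$.
\end{proof}

\begin{remark}
The proof of (b) shows that a continuous generator exists whenever $\sum_j2^j\,|\phi[2^{-j}]|^2<\infty$. By (c), the exponent $1/2$ is sharp for the existence of a generator. We have not determined the exponent $\alpha_M$ of Corollary \ref{cor:crit}. The value $1/4$ comes from the factor $r^{-2}$ in Lemma \ref{lem:step}(c). A construction without this factor would give every exponent below $1/2$.
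\end{remark}

\begin{remark}
We do not know whether every closed symplectic manifold of dimension at least four carries a limit flow that is ergodic on the whole manifold. Lemma \ref{lem:gain} uses a linear flow, and on a general $M$ such a flow has to be cut off somewhere.
\end{remark}

\begin{thebibliography}{BHS}
\small
\bibitem[AK]{AK} D.~V. Anosov and A.~B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. 23 (1970), 1--35.
\bibitem[Ba]{Ba} S. Barannikov, \emph{The framed Morse complex and its invariants}, Adv. Soviet Math. 21 (1994), 93--115.
\bibitem[BHS]{BHS} L. Buhovsky, V. Humili\`ere and S. Seyfaddini, \emph{The action spectrum and $C^0$ symplectic topology}, Math. Ann. 380 (2021), 293--316.
\bibitem[BO]{BO} L. Buhovsky and E. Opshtein, \emph{Some quantitative results in $C^0$ symplectic geometry}, Invent. Math. 205 (2016), 1--56.
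\bibitem[BS]{BS} L. Buhovsky and S. Seyfaddini, \emph{Uniqueness of generating Hamiltonians for topological Hamiltonian flows}, J. Symplectic Geom. 11 (2013), 37--52.
\bibitem[EP]{EP} Y. Eliashberg and L. Polterovich, \emph{Bi-invariant metrics on the group of Hamiltonian diffeomorphisms}, Internat. J. Math. 4 (1993), 727--738.
\bibitem[FH]{FH} A. Fathi and M.~R. Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque 49 (1977), 37--59.
\bibitem[Gu]{Gu} M. Gubinelli, \emph{Controlling rough paths}, J. Funct. Anal. 216 (2004), 86--140.
\bibitem[Hu]{Hu} V. Humili\`ere, \emph{On some completions of the space of Hamiltonian maps}, Bull. Soc. Math. France 136 (2008), 373--404.
\bibitem[HLS]{HLS} V. Humili\`ere, R. Leclercq and S. Seyfaddini, \emph{New energy-capacity-type inequalities and uniqueness of continuous Hamiltonians}, Comment. Math. Helv. 90 (2015), 1--21.
\bibitem[Ka]{Ka} A.~B. Katok, \emph{Ergodic perturbations of degenerate integrable Hamiltonian systems}, Math. USSR Izv. 7 (1973), 535--571.
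\bibitem[Oh]{Oh} Y.-G. Oh, \emph{The group of Hamiltonian homeomorphisms and continuous Hamiltonian flows}, Contemp. Math. 512 (2010), 149--177.
\bibitem[OM]{OM} Y.-G. Oh and S. M\"uller, \emph{The group of Hamiltonian homeomorphisms and $C^0$-symplectic topology}, J. Symplectic Geom. 5 (2007), 167--219.
\bibitem[OU]{OU} J.~C. Oxtoby and S.~M. Ulam, \emph{Measure-preserving homeomorphisms and metrical transitivity}, Ann. of Math. 42 (1941), 874--920.
\bibitem[Sc]{Sc} F. Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter, 2005.
\bibitem[Se]{Se} S. Seyfaddini, \emph{$C^0$-limits of Hamiltonian paths and the Oh--Schwarz spectral invariants}, Int. Math. Res. Not. (2013), 4920--4960.
\bibitem[Si]{Si} J.-C. Sikorav, \emph{Probl\`emes d'intersections et de points fixes en g\'eom\'etrie hamiltonienne}, Comment. Math. Helv. 62 (1987), 62--73.
\bibitem[Th]{Th} D. Th\'eret, \emph{A complete proof of Viterbo's uniqueness theorem on generating functions}, Topology Appl. 96 (1999), 249--266.
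\bibitem[Us]{Us} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 57--128.
\bibitem[V1]{V92} C. Viterbo, \emph{Symplectic topology as the geometry of generating functions}, Math. Ann. 292 (1992), 685--710.
\bibitem[V2]{V06} C. Viterbo, \emph{On the uniqueness of generating Hamiltonian for continuous limits of Hamiltonians flows}, Int. Math. Res. Not. (2006), Art. ID 34028.
\bibitem[V3]{V22} C. Viterbo, \emph{Inverse reduction inequalities for spectral numbers and applications}, arXiv:2203.13172.
\end{thebibliography}

\end{document}
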